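\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
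\DeclareMathOperator{\Hom}{Hom}

\title[The structure of zero entropy automorphisms]{The structure of zero entropy automorphisms of projective manifolds and their invariant measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the structure of zero entropy automorphisms of complex projective manifolds in every dimension. Either there is a non-constant invariant rational function, or the manifold is a bundle over its Albanese variety with almost homogeneous fibers, on which an iterate acts by projective transformations. Thus every zero entropy automorphism is integrable. We deduce that all its ergodic invariant measures are, up to an iterate, isomorphic to nilsystems, and we extend Gizatullin's theorem on first integrals to all dimensions. The main step shows that dynamics of discrete Painlev\'e type, which exists for birational maps, never occurs in an automorphism.
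\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an automorphism of a complex projective manifold $X$. By the theorems of Gromov and Yomdin, $f$ has zero entropy exactly when its action on cohomology is quasi-unipotent. For surfaces this condition determines the dynamics. If the action has infinite order, then $f$ preserves a genus one fibration, and unless $X$ is birational to an abelian surface, an iterate preserves every fiber. The rational case is Gizatullin's theorem \cite{Gi}; see also \cite{Ca2}.

In higher dimension, Dinh, Lin, Oguiso and Zhang \cite{DLOZ} bounded the Jordan blocks of $f^*$ in terms of $\dim X$, and Hu and Jiang \cite{HJ1,HJ2} obtained sharp bounds for the growth of degrees and volumes. These results are numerical. The geometric question behind them is whether $f$ is always built from algebraic groups; see \cite[\S3]{Ca2}, and \cite{BG,CPR,OZ,RRZ} for special cases. We show that it is.

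\subsection{The structure theorem}

A \emph{first integral} of $f$ is a non-constant rational function $u$ with $u\circ f=u$. There is none if and only if some orbit is Zariski dense \cite{AC}. An automorphism is \emph{wild} if it has no proper periodic subvariety \cite{RRZ}.

\begin{theorem}\label{t:main}
Let $f$ be a zero entropy automorphism of a complex projective manifold $X$, without first integral. After replacing $f$ by an iterate, the following hold.
\begin{enumerate}
\item The Albanese map $X\to A$ is a locally trivial fiber bundle. A linear algebraic group acts on its fiber with a dense orbit.
\item The induced automorphism of $A$ is wild and has unipotent linear part.
\item $X$ embeds equivariantly over $A$ in a projective bundle $\PP(\cE)$. After base change by an isogeny, $\cE$ has an invariant full flag of subbundles.
\end{enumerate}
\end{theorem}

When there are first integrals, the theorem applies to their generic level set. This gives a statement valid for all $f$.

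\begin{theorem}\label{t:int}
Every zero entropy automorphism of a complex projective manifold $X$ is integrable. That is, after an equivariant blow-up, an iterate preserves a tower of fibrations
$$X=X_r\to X_{r-1}\to\cdots\to X_0=\mathrm{point}$$
and an ample class on the generic fiber of each step.
\end{theorem}

\subsection{Invariant measures}

A \emph{nilsystem} is a translation on a compact quotient of a nilpotent Lie group, not necessarily connected, by a lattice, equipped with the Haar measure. We obtain a measure rigidity theorem with no assumption on the measure or on $X$.

\begin{theorem}\label{t:nil}
Let $f$ be a zero entropy automorphism of a complex projective manifold and let $\mu$ be an ergodic invariant probability measure. For some $N\ge1$, each ergodic component of $(f^N,\mu)$ is measurably isomorphic to a nilsystem. In particular, if $\mu$ is weakly mixing, then it is a Dirac mass.
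\end{theorem}

\subsection{First integrals and dense orbits}

The next statement is Gizatullin's theorem in arbitrary dimension. It applies for instance to all rationally connected manifolds.

\begin{corollary}\label{c:giz}
Let $f$ be a zero entropy automorphism of a complex projective manifold $X$ acting on cohomology with infinite order. If $b_1(X)=0$, or if $f$ has a periodic point, then $f$ has a first integral.
\end{corollary}

We also obtain the conjecture of Bell and Ghioca \cite[Conjecture 1.3]{BG} and the Zariski dense orbit conjecture for these automorphisms.

\begin{corollary}\label{c:zdo}
Under the assumptions of Theorem \ref{t:main}, the union of all proper periodic subvarieties is not Zariski dense. If $X$ and $f$ are defined over $\overline\Q$, some $\overline\Q$-point has a Zariski dense orbit.
\end{corollary}

\subsection{Systems of Painlev\'e type}

Finding one invariant fibration is not enough for an induction. On its generic fiber, $f$ acts only semilinearly, and Gizatullin's theorem is false for semilinear maps. The discrete Painlev\'e equations have zero entropy and unbounded degrees, but preserve no fibration \cite{Sa,Ma}. We say that any semilinear system with these three properties is of \emph{Painlev\'e type}. Such systems occur as fibers of birational maps (see \S\ref{s:ex}), and we must show that they are never fibers of automorphisms.

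In \S\ref{s:P} we prove that a system of Painlev\'e type carries a degenerating family of polarizations whose volumes and Seshadri constants stay bounded above and below, and that it cannot exist over a point. In \S\ref{s:proof} we exclude families of such systems over a curve with a fixed point and over an abelian variety. By induction, these are the only cases to consider.

We use two results from the 2026 preprints \cite{O1,O2}: abundance, and the existence of minimal models for generalized pairs. They are stated in \S\ref{ss:bir}. The idea of making a jet determinant vanish along the diagonal of a $\PP^1$-bundle over the square of a variety is also taken from \cite{O1}. We use a version in characteristic zero; related determinants appear in \cite{Xu}. Differentiation and gap arguments come from \cite{EKL,HK,AI}, and our zero estimate follows \cite{Ph}. The vanishing in Lemma \ref{l:top}(3) is modeled on \cite{HJ1}, and the use of direct images in \S\ref{ss:ab} on \cite{CH}.

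\subsection*{Terminology and Notation}

Ground fields $k$ are algebraic closures of finitely generated extensions of $\C$, so they are abstractly isomorphic to $\C$. A \emph{fibration} is a dominant rational map with irreducible general fiber. It is \emph{non-trivial} if base and fiber have positive dimension. Generic fibers are geometric. A \emph{b-class} on $W$ is a numerical divisor class on some smooth birational model, identified with its pullbacks. We put $q(W)=h^1(\cO_W)$.

For divisor classes, $\xi\le\xi'$ means that $\xi'-\xi$ is pseudo-effective. For classes or numbers, $\lesssim$ means $\le$ up to a positive factor independent of the parameters $m$ and $\ell$, and $\simeq$ means that both inequalities hold. The integer $\ell$ is always chosen last, large and divisible.

\section{Systems and their fibers}

\subsection{Systems}

A \emph{system} over $k$ is a smooth projective $k$-variety $W$ with a scheme automorphism $f$ that induces an automorphism of $k$ and is quasi-unipotent on $N^1(W)$. The last condition means that the degrees of the iterates grow polynomially. The system is \emph{autonomous} if $f$ is $k$-linear. We freely replace $f$ by an iterate. In particular, we assume that $\nabla:=f^*-\mathrm{Id}$ is nilpotent on $N^1(W)$, so that periodic classes are invariant.

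Resolution and principalization are functorial, hence equivariant. The base of an invariant fibration has a model which is a system: resolve the closure of the family of fibers in the Hilbert scheme. After an equivariant blow-up the fibration is a morphism. Its generic fiber is a system once we extend $f$ to the algebraic closure of the function field of the base. Likewise, equivariant finite covers and periodic prime divisors over $W$ have models which are systems.

We call $W$ \emph{bounded} if $\nabla=0$. This holds if and only if some big b-class is invariant. Hence boundedness is invariant under dominant generically finite maps, and a system that maps generically finitely into a bounded one is bounded. We call $W$ \emph{integrable} if it has a tower of invariant fibrations ending at a point, with bounded generic fibers. We call $W$ \emph{primitive} if $\dim W>0$ and no iterate preserves a non-trivial fibration. It is of \emph{Painlev\'e type} if it is primitive and unbounded. Such a system is not integrable.

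\begin{lemma}\label{l:base}
Let $X$ be an integrable autonomous system over $\C$ and let $E$ be a system over $k$. Assume that $\C(X)$ embeds equivariantly in $k(E)$ and that $k(E)$ is finite over the compositum $k\cdot\C(X)$. Then $E$ is integrable.
\end{lemma}

\begin{proof}
Let $(X_i)$ be a tower for $X$. The algebraic closures of the fields $k\cdot\C(X_i)$ in $k(E)$ define a tower $(E_i)$. The generic fiber of $E_{i+1}\to E_i$ maps generically finitely into a base change of the generic fiber of $X_{i+1}\to X_i$. So it is bounded.
\end{proof}

\subsection{The top class}

Fix an ample line bundle $L$ on a system $W$. Let $e=e(W)$ be the largest integer with $\nabla^eL\not\equiv0$. We call $\theta:=\nabla^eL$ the \emph{top class}. Letting $m\to\pm\infty$ in $f^{m*}L\equiv\sum\binom mi\nabla^iL$, we see that $\theta$ is nef and $e$ is even. Since $\pm\xi\lesssim L$ for every class $\xi$, we have $\nabla^{e+1}=0$. Thus $W$ is bounded if and only if $e=0$.

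\begin{lemma}\label{l:top}
Assume that $e>0$ and put $L_m=\sum_{j=0}^mf^{j*}L$.
\begin{enumerate}
\item We have $\pm\nabla^iL\lesssim m^{-i-1}L_m$. For fixed $j$ and large $m$, the class $2L_m-f^{j*}L_m$ is ample.
\item We have $m^{-e}L_m\lesssim m\theta+L/m$.
\item If $\xi_1,\dots,\xi_c$ are invariant b-classes, $a+b+c=\dim W$ and $a>b$, then $\theta^aL^b\xi_1\cdots\xi_c=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The degree $p(j)$ of $f^{j*}L$ on a curve is a polynomial of degree at most $e$, positive on the integers. By equivalence of norms on such polynomials, its $i$-th difference is $O(m^{-i-1}\sum_{j=0}^mp(j))$ on $[-m,2m]$, uniformly in the curve. Both assertions follow.

(2) Put $\beta=\nabla^{e-1}L$. In $N^1(W)$ we have $m^{-e}L_m=O(m)\theta+O(1)\beta+O(1/m)$. The classes $m^{1-e}f^{\pm m*}L=O(m)\theta\pm\beta/(e-1)!+O(1/m)$ are nef, so $\pm\beta\lesssim m\theta+L/m$.

(3) The span $V$ of the $\nabla^iL$ is an irreducible $\mathfrak{sl}_2$-module with raising operator $\log f^*$, in which $L$ has weight $-e$ and $\theta$ has weight $e$. The tensor $\theta^aL^b\in\Sym^{a+b}V$ has positive weight, so it lies in the image of $\log f^*$. Every invariant linear form vanishes on this image.
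\end{proof}

\begin{lemma}\label{l:e}
Let $W\to Y$ be a fibration of systems with generic fiber $F$. If $Y$ is bounded and $q(F)=0$, then $e(W)=e(F)$.
\end{lemma}

\begin{proof}
The line bundle $\nabla^{e(F)+1}L$ is torsion on $F$, so it is $\Q$-linearly equivalent to a vertical divisor. Such a divisor is a combination of pullbacks from $Y$ and of prime divisors lying over the discriminant. The latter are periodic. Hence $e(F)\le e(W)\le e(F)+1$, and both exponents are even.
\end{proof}

\subsection{Results from birational geometry}\label{ss:bir}

Let $W$ be smooth and projective and let $M$ be a nef $\Q$-divisor on $W$.

\smallskip\noindent
(B1) \emph{If $(W,\Delta)$ is a klt $\Q$-pair and $K_W+\Delta+M$ is pseudo-effective, then some $(K_W+\Delta+M)$-MMP ends with a minimal model} \cite{O2}, \cite[Theorem A]{TX}.

\smallskip\noindent
(B2) \emph{The canonical divisor of a minimal model of $W$ is semiample} \cite{O1}.

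\smallskip\noindent
(B3) \emph{If $K_W+M$ is pseudo-effective, every subsheaf $\cG\subset\Omega_W$ satisfies $c_1(\cG)\le K_W+M$.} This follows from \cite[Theorem 1.3]{CP}, applied to a general boundary in the class of $M$ plus a small ample class. Maximal slopes with respect to movable classes add under tensor products \cite[\S2]{CP}. So a subsheaf of rank $r$ of $\Omega_W^{\otimes q}$ has $c_1\le rq(K_W+M)$.

\smallskip\noindent
(B4) \emph{Let $\pi:W\to C$ be a morphism with connected fibers onto a curve, with fiber class $\phi$. Let $\cL\equiv\lambda K_{W/C}+G+H+a\phi$ be a line bundle, where $\lambda\ge1$ is an integer, $H$ is an ample $\Q$-divisor, $G\ge0$, $(W,G/\lambda)$ is klt and $a\in\Q$. If $a=0$ or $\pi$ is smooth, then all Harder--Narasimhan slopes of $\pi_*\cL$ are at least $a$.} The case $a=0$ is \cite{PT}. The other case follows by a finite base change.

\smallskip
We also use the nef reduction \cite{B+} of a nef line bundle. This fibration contracts a curve through a very general point exactly when the curve has degree zero. Its base is a point only if the bundle is numerically trivial. For standard facts on volumes we refer to \cite{La}.

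\section{Multiplicities and Wronskians}

Let $Z$ be smooth and projective of dimension $n$ over $k$. We fix a countable algebraically closed subfield $k_0$, stable under the field automorphisms involved, over which all varieties, maps and line bundles under discussion are defined. A point of $Z(k)$ is \emph{generic} if it lies in no proper $k_0$-subvariety. All generic points are conjugate under $\Aut(k/k_0)$.

\subsection{Base loci and fibrations}

Let $M$ be a big $\Q$-line bundle and $\Sigma\subset Z$ a finite set. Let $\Bs(t,\Sigma)$ be the intersection of all effective $\Q$-divisors $D\sim_\Q M$ having multiplicity at least $t$ at each point of $\Sigma$. For a generic point $x$, put
$$\eps(M)=\sup\{t: x\text{ is isolated in }\Bs(t,x)\},\qquad \tau(M)=\sup\{t:\Bs(t,x)\ne Z\}.$$
The function $\tau$ is homogeneous and increasing on the big cone.

\begin{lemma}\label{l:bezout}
We have $\eps(M)^n\le\vol(M)\le\tau(M)^n$. Let $V_1,\dots,V_N$ be distinct components of codimension $c$ of $\Bs(t,\Sigma)$, each containing a generic point. If all divisors defining $\Bs(t,\Sigma)$ have multiplicity at least $\delta$ along each $V_i$, then $N\delta^c\eps(M)^{n-c}\le\vol(M)$.
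\end{lemma}

\begin{proof}
The upper bound for the volume follows by counting jets. Let $M_\ell$ be the moving part of $|\ell M|$ on a resolution defined over $k_0$, so that $M_\ell^n\le\ell^n\vol(M)$. If $t'<\eps(M)$ and $V$ contains a generic point, then $M_\ell^{\dim V}\cdot V\ge(\ell t')^{\dim V}$. Taking $V=Z$ gives the lower bound. Now intersect successively $c$ general divisors defining $\Bs(t,\Sigma)$, discarding the base components of smaller codimension. Since $M_\ell$ is nef, we get $(\ell\delta)^c\sum M_\ell^{n-c}\cdot V_i\le M_\ell^n$.
\end{proof}

\begin{lemma}\label{l:diff}
Let $v\in\Bs(t,\Sigma)$ be a generic point of $Z$. If an effective $D\sim_\Q M$ has multiplicity at least $t'$ on $\Sigma$, then it has multiplicity at least $t'-t$ at $v$.
\end{lemma}

\begin{proof}
Write $\ell D=\mathrm{div}(s)$. The derivations of $k$ over $k_0$ act on $H^0(Z,\ell M)$, and they lower the order at any point by at most one. Let $z_i$ be \'etale coordinates near $v$ defined over $k_0$. The $z_i(v)$ are algebraically independent, so there are derivations with $\partial_i(z_j(v))=\delta_{ij}$. On initial forms at $v$, the derivation $\partial_i$ acts as $-\partial/\partial z_i$. Hence some derivative of $s$ of order $\ord_vs$ does not vanish at $v$. It has order at least $\ell t'-\ord_vs$ on $\Sigma$, and this number must be less than $\ell t$.
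\end{proof}

\begin{proposition}\label{p:gap}
Let $\kappa\ge2$ be an integer and assume that $\tau(M)>2(3\kappa)^{n+1}\eps(M)$. Then $Z$ has a non-trivial fibration with the following properties.
\begin{enumerate}
\item It is preserved by every semilinear birational self-map $g$ defined over $k_0$ such that $\kappa M-g^*M$ is big.
\item If an effective $D\sim_\Q M$ has multiplicity $t'$ at a generic point, then it has multiplicity at least $t'-\tau(M)/2$ along the fiber through that point.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\eps(M)<t<\tau(M)/2$, the function $\dim_x\Bs(t,x)$ is non-decreasing with values in $[1,n-1]$. So it takes a constant value $d$ on some interval $[t,3\kappa t]$ in this range.

Let $t'\in[t,\kappa t]$ and let $V$ be a $d$-dimensional component of $\Bs(t',x)$ through $x$. Let $y\in V$ be generic over the algebraic closure $k_1$ of $k_0(x)$. By Lemma \ref{l:diff}, $\Bs(t',y)\subset\Bs(3t',x)$. If $V'$ is a component of $\Bs(t',y)$ through $y$, the smallest $k_1$-subvariety containing $V'$ contains $V$ and lies in $\Bs(3t',x)$. So it equals $V$. Hence $V$ is the only component of $\Bs(t',y)$ through $y$.

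By conjugation, for every generic $x$ there is a single component $V(x)$ of $\Bs(t',x)$ through $x$. It does not depend on $t'\in[t,\kappa t]$, and $V(y)=V(x)$ for generic $y\in V(x)$. So the $V(x)$ are the fibers of a rational map to the Hilbert scheme. Lemma \ref{l:diff} gives (2).

For (1), choose an effective $D_0\sim_\Q\kappa M-g^*M$ defined over $k_0$. If $D$ has multiplicity at least $\kappa t$ at $g(x)$, then $(g^*D+D_0)/\kappa$ contains $V(x)$, so $D$ contains $g(V(x))$. Thus $g(V(x))\subset\Bs(\kappa t,g(x))$, and $g(V(x))=V(g(x))$.
\end{proof}

\subsection{Tensors and Wronskians}

\begin{lemma}\label{l:tensor}
Let $Q\ge K_Z+M\ge0$ with $M$ nef. Let $\cL$ be a line bundle and $\xi$ a big $\Q$-line bundle with $\cL+qQ\le\xi$.
\begin{enumerate}
\item We have $h^0(\Sym^q\Omega_Z\otimes\cL)\le C_n(q+1)^{n-1}(\tau(\xi)+1)^n$.
\item If a non-zero section of $\Omega_Z^{\otimes q}\otimes\cL$ vanishes to order $a$ on a finite set $\Sigma$, then some effective $D\sim_\Q2\xi$ has multiplicity at least $a-nq$ on $\Sigma$.
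\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a subsheaf $\cG$, of rank $r$ say, maximizing $h^0(\cG)/r$. We may assume that this ratio is positive. Then $\cG$ is generically generated by its sections. Suppose that $h^0(\cG)\ge2r\binom{a+n-1}{n}$. The sections vanishing to order $a$ at a very general point form a space of at least half the dimension. By maximality they generate a subsheaf of rank at least $r/2$. So $\det\cG$ has a non-zero section vanishing to order $ra/2$ there. By (B3) we have $c_1(\cG)\le r\xi$, whence $a\le2\tau(\xi)$. This bounds the maximal ratio.

(2) Let $p:Z'\to Z$ be the blow-up of $\Sigma$, with exceptional divisor $E$. The section gives a non-zero map $\cO(aE)\otimes p^*\cL^{-1}\to\Omega_{Z'}^{\otimes q}$. By (B3) on $Z'$, the class $p^*\xi-(a-(n-1)q)E$ is pseudo-effective. It becomes big after adding $p^*\xi$.
\end{proof}

\begin{lemma}\label{l:wronski}
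Let $\cF$ be either $T_Z$ or the saturated relative tangent sheaf of a morphism $\pi:Z\to C$ onto a curve. Let $\cM$ be a line bundle and $V\subset H^0(Z,\cM^{\oplus r})$ a subspace of dimension $h$. Assume that no non-zero element of $V$, restricted to the leaf through a generic point, vanishes there to order greater than $t$.

Then there are $q\le ht$ and a non-zero section $w$ of the reflexive hull of $(\cF^*)^{\otimes q}\otimes\cM^h$ such that
$$\ord_zw\ge\sum_i\ord_zs_i-ht$$
for every point $z$ where $\cF$ is a subbundle and every basis $(s_i)$ of $V$. In the relative case one may take any basis of $V\otimes\cO_{C,\pi(z)}$.
\end{lemma}

\begin{proof}
Outside a set of codimension two, let $J$ be the bundle of $t$-jets of $\cM^{\oplus r}$ along $\cF$. The wedge product of the jets of the $s_i$ is a non-zero section of $\bigwedge^hJ$. Up to a unit it does not depend on the basis, and it satisfies the inequality. The bundle $\bigwedge^hJ$ has a filtration whose graded pieces embed in sums of copies of $(\cF^*)^{\otimes q}\otimes\cM^h$ with $q\le ht$. Take for $w$ a non-zero component of the leading term.
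\end{proof}

\section{Systems of Painlev\'e type}\label{s:P}

In this section $F$ is a system of Painlev\'e type, with top class $\theta$. Its dimension $d$ is at least $2$.

\subsection{First properties}

\begin{lemma}\label{l:first}
\begin{enumerate}
\item A primitive system with $q>0$ is bounded, and it is of general type or birational to an abelian variety. In particular $q(F)=0$.
\item A line bundle on $F$ with periodic class has $h^0\le1$. There are finitely many periodic prime divisors; we denote their sum by $\Theta$.
\item There is a rational $c_0\ge0$ such that $K_F+c_0\theta\sim_\Q\Xi$, where $\Xi\ge0$ is supported on $\Theta$ and its components are exactly the exceptional divisors of a birational contraction $F\dashrightarrow F'$. If $c_0>0$, then $F$ is rationally connected.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By primitivity the Albanese map is generically finite onto its image, and the Iitaka fibration is trivial. So the variety is of general type, hence bounded, or it is birational to an abelian variety by Kawamata's theorem. The top class of an unbounded abelian variety is nef, non-zero and not big, so its kernel defines a non-trivial invariant fibration.

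(2) If $h^0\ge2$, the Iitaka fibration of the line bundle is invariant and non-constant. Then the line bundle is big and $F$ is bounded, which is false. It follows that the periodic prime divisors have linearly independent classes.

(3) Suppose first that $K_F$ is pseudo-effective. By (B1), (B2) and (2), $F$ has a minimal model with torsion canonical divisor, and we take $c_0=0$.

Otherwise $F$ is uniruled, hence rationally connected by primitivity. The nef reduction of $\theta$ is birational, so $\theta\cdot\Gamma\ge1$ for every curve $\Gamma$ through a very general point. Suppose that $c\ge0$ and $K_F+c\theta$ is not pseudo-effective. By \cite{BCHM}, a small ample perturbation of this class leads to a Mori fiber space with terminal general fiber. These Fano varieties are bounded \cite{Bi}. General complete intersection curves in them avoid any given set of codimension two. We obtain a covering family of curves $\Gamma$ on $F$ with
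$$c\,\theta\cdot\Gamma<-K_F\cdot\Gamma\le b,$$
where $b$ depends only on $d$. So $c_0=\min\{c:K_F+c\theta\ge0\}$ exists. For $c_0/2<c<c_0$, the ratio $-K_F\cdot\Gamma/\theta\cdot\Gamma$ lies in $(c,c_0]$ and in a fixed finite set. It therefore equals $c_0$ when $c$ is close to $c_0$.

Thus $c_0$ is rational and $K_F+c_0\theta$ is trivial on a covering family. Let $F'$ be a minimal model given by (B1). The resulting nef b-class is the positive part of $K_F+c_0\theta$, so it is invariant. Its nef reduction has positive-dimensional fibers, so by primitivity it is numerically trivial. This gives $\Xi$, which is periodic by (2).
\end{proof}

By (1) and (2), a line bundle on $F\times F$ with periodic class is an exterior product of line bundles with $h^0\le1$. In particular, the periodic prime divisors of $f\times f$ are pulled back from $\Theta$.

\begin{lemma}\label{l:square}
The two projections are the only non-trivial fibrations of $F\times F$ preserved by an iterate of $f\times f$.
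\end{lemma}

\begin{proof}
Write $T_{F\times F}=T_1\oplus T_2$. An invariant saturated subsheaf of rank $r$ of $T_1$ is given by an element of $H^0(\bigwedge^rT_F\otimes\cL_1)\otimes H^0(\cL_2)$, where the $\cL_i$ have periodic classes. As $h^0(\cL_2)=1$, it is pulled back from $F$.

Let $\cF$ be the foliation of a non-trivial invariant fibration $\varphi:F\times F\dashrightarrow Y$. Then $\cF\cap T_i$ and the saturated image of $\cF$ in $T_i$ come from invariant subsheaves of $T_F$. These are tangent to the slices and to the projections of the fibers of $\varphi$, respectively. So they define fibrations of $F$, and they equal $0$ or $T_F$. If $\cF$ contains some $T_i$, then $\varphi$ is a projection by primitivity. Otherwise $\dim Y=d$ and $\varphi$ is generically finite on general slices in both directions.

Consider the latter case on an equivariant blow-up where $\varphi$ is a morphism. For $H$ ample on $Y$, the class $\varphi^*H$ is the sum of big classes from the two factors and of periodic exceptional divisors. So $Y$ is unbounded, and its top class satisfies $\varphi^*\theta_Y=\theta_1+\theta_2$, with $\theta_i$ nef and pulled back from the $i$-th factor. Let $\nu>0$ be the numerical dimension of $\theta_Y$. Restricting to slices, we see that each $\theta_i$ has numerical dimension $\nu$. Then $\theta_1+\theta_2$ has numerical dimension $2\nu$, a contradiction.
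\end{proof}

\subsection{Bounds for volumes}\label{ss:vol}

Let $W$ be either $F$ itself, or a system with an equivariant morphism $W\to C$ onto a curve whose generic fiber is $F$. Let $\phi$ be zero in the first case and the class of a fiber in the second. By Lemma \ref{l:e}, the top class $\theta$ of $W$ restricts to that of $F$. We also write $\Theta$ for the closure of its image in $W$. Choose a rational $\delta_0>0$ with $(W,\delta_0\Theta)$ klt and an integer $\lambda>\max(c_0,2\dim W)$. Put
$$Q=K_W+\delta_0\Theta+\lambda(\theta+\phi),\qquad R_m=m\theta+Q+L/m.$$
The class $Q$ is invariant. We have $K_W+\lambda(\theta+\phi)\ge0$; in the second case this holds because $K_{W/C}+\lambda\theta\ge0$ by (B4).

\begin{lemma}\label{l:upper}
On some smooth model over $W$ there is a nef $\Q$-divisor $\eta$, with invariant b-class and with $Q-\eta$ effective, such that $S_m=m\theta+\eta+L/m$ satisfies
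$$\vol(R_m|_F)\lesssim(S_m|_F)^d\lesssim1.$$
\end{lemma}

\begin{proof}
Run a $Q$-MMP $W\dashrightarrow W'$ as in (B1). Since $\lambda>2\dim W$, the bound on lengths of extremal rays shows that every step is trivial for $\theta$ and $\phi$, which therefore remain nef and Cartier. Let $\eta$ be the pullback of the image of $Q$ to a common resolution. It is the positive part of $Q$, so it is invariant. The image of $R_m$ on $W'$ pulls back to $m\theta+\eta+L'/m$, where $L'\lesssim L$ is fixed. Volumes do not decrease under birational contractions, which gives the first inequality. The second follows from Lemma \ref{l:top}(3).
\end{proof}

For the rest of this section we take $W=F$ and put
$$P_m=m^{-e}L_m+Q.$$
By Lemma \ref{l:top}, we have $P_m\lesssim R_m$, and $2P_m-f^{j*}P_m$ is big for fixed $j$ and large $m$. Since $F$ is primitive, Proposition \ref{p:gap} and Lemma \ref{l:bezout} give
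\begin{equation}\label{e:bal}
\eps(P_m)\simeq\vol(P_m)^{1/d}\simeq\tau(P_m).
\end{equation}

\begin{proposition}\label{p:lower}
The numbers $\eps(P_m)$, $\tau(P_m)$, $\vol(P_m)$, $\tau(R_m)$ and $\vol(R_m)$ are all $\simeq1$.
\end{proposition}

\begin{proof}
It suffices to show that $\vol(P_m)\gtrsim1$. Indeed, take then a Fujita approximation $H\le P_m$, with $H$ nef on a model and $H^d\gtrsim1$. By Lemma \ref{l:upper}, $H^{d-1}L/m\le\vol(P_m+L/m)\lesssim1$. Siu's inequality gives $L/m\lesssim P_m$. So $R_m\simeq P_m$ by Lemma \ref{l:top}, and we conclude by \eqref{e:bal} and Lemma \ref{l:upper}.

Suppose that $\epsilon:=\tau(P_m)$ tends to zero along a subsequence, and write $P=P_m$.

\medskip\noindent
\textbf{Claim.} \emph{Let $B$ be a line bundle with $\pm B\lesssim P$, such that $f^*B-B$ is linearly equivalent to a divisor supported on $\Theta$. Then a non-zero multiple of $B$ is linearly equivalent to such a divisor.}

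\medskip
By Lemma \ref{l:top}(1), the claim applies to a multiple of $\theta$, and then to a multiple of $\beta=\nabla^{e-1}L$. So $\beta$ has periodic class and $\theta=\nabla\beta\equiv0$, a contradiction. It remains to prove the claim.

Subscripts denote pullbacks from the factors of $F\times F$. Let $p:Z\to F\times F$ be the $\PP^1$-bundle compactifying the line bundle $B_1-B_2$. Let $Z_0$ and $Z_\infty$ be its two sections, and put $M=P_1+P_2+Z_0+Z_\infty$. Under the action of $\Gm$ on the fibers,
\begin{equation}\label{e:weights}
H^0(Z,\ell M)=\bigoplus_{|j|\le\ell}H^0(F,\ell P+jB)\otimes H^0(F,\ell P-jB).
\end{equation}
As $\pm B\lesssim P$, this gives $\vol(M)\simeq\epsilon^{2d}$. Hence $\eps(M)\lesssim\epsilon^{2d/(2d+1)}$.

\smallskip
\emph{Step 1: $\tau(M)\gtrsim\epsilon^{d/(d+1)}$.} The canonical trivialization of $B_1-B_2$ on the diagonal lifts it to a subvariety $\Delta\subset Z$. We have $M|_\Delta=2P$, and the conormal bundle of $\Delta$ has graded pieces $\Omega_F$ and $\cO_F$. Recall that $Q\le P$. By Lemma \ref{l:tensor}(1), for $s\le1$, vanishing to order $\ell s$ along $\Delta$ imposes $\lesssim(\ell s)^{d+1}(\ell\epsilon)^d$ conditions on $V=H^0(Z,\ell M)$. So for some $s\simeq\epsilon^{d/(d+1)}$, a subspace of at least half the dimension $h$ of $V$ vanishes to this order.

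Suppose that $\tau(M)\le s/(4d+4)$. Apply Lemma \ref{l:wronski} with $t=\lfloor\ell\tau(M)\rfloor$. Since $V$ is stable under $\Gm$, the section $w$ vanishes to order at least $h\ell(s/2-\tau(M))$ along every translate of $\Delta$, hence along the preimage of the diagonal.

Regard $w$ as a tensor with logarithmic poles on $Z_0+Z_\infty$, and restrict it to $p^{-1}(F\times\{x\})$ for generic $x$. There the logarithmic cotangent bundle of $Z$ is filtered by $p^*\Omega_F$ and trivial bundles. Take a non-zero leading component and decompose it as in \eqref{e:weights}. We get a non-zero section of $\Omega_F^{\otimes q}\otimes(h\ell P+jB)$, with $q\le h\ell\tau(M)$ and $|j|\le h\ell$, which vanishes at $x$ to at least the above order. Lemma \ref{l:tensor}(2) yields
$$s/4\le s/2-(d+1)\tau(M)\lesssim\epsilon.$$
This is impossible as $\epsilon\to0$.

\smallskip
\emph{Step 2: an invariant fibration of $Z$.} By the assumption on $B$, the map $f\times f$ lifts to a birational map $g$ of $Z$. It is linear on the fibers and is an isomorphism over $(F\setminus\Theta)^2$. Since $\Theta\lesssim Q\le P$, we have $g^*M\lesssim M$. By Step 1, $\tau(M)/\eps(M)\to\infty$. So Proposition \ref{p:gap} gives, for large $m$, a non-trivial fibration of $Z$ preserved by $g$ and by $\Gm(k_0)$, hence by $\Gm$.

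Its fibers do not contain the fibers of $p$. Otherwise, by Proposition \ref{p:gap}(2), some $D\sim_\Q M$ would have multiplicity at least $\tau(M)/3$ along a generic fiber of $p$. By \eqref{e:weights}, such a multiplicity is $\lesssim\epsilon$.

\smallskip
\emph{Step 3: conclusion.} Let $K\subset k(Z)$ be the function field of the base. Since $\Gm$ acts non-trivially on $K$, it has an eigenfunction $u\in K$ of weight $j\ne0$. The field $K_0=K\cap k(F\times F)$ is invariant, algebraically closed in $k(F\times F)$, and of transcendence degree less than $2d$. By Lemma \ref{l:square} it lies in the function field of one factor, say the second. Moreover $g^*u/u\in K_0$.

View $u$ as a rational section of $\pm j(B_1-B_2)$. The components of its divisor that dominate the second factor and do not lie in $\Theta\times F$ are permuted by $f\times f$. There are no such periodic divisors. Restricting $u$ to a general $F\times\{x\}$ proves the claim.
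\end{proof}

\subsection{The autonomous case}

\begin{proposition}\label{p:point}
No autonomous system is of Painlev\'e type.
\end{proposition}

\begin{proof}
Suppose that $F$ is autonomous. Put $Z=F\times F$, $n=2d$, $g=f\times f$, $P=P_m$ and $M=P_1+P_2$. By Proposition \ref{p:lower}, $\eps(M)\simeq\vol(M)\simeq1$. By Lemma \ref{l:square} and \cite{AC}, generic points of $Z$ have Zariski dense orbits.

\medskip\noindent
\textbf{Claim.} \emph{For every $\delta>0$ there is $N$ such that, for large $m$ and generic $z$, no effective $D\sim_\Q M$ has multiplicity at least $\delta$ at all points $g^j(z)$ with $|j|\le N$.}

\medskip
Suppose that this fails for $N=nN_0$ and some large $m$. For $0\le i\le n$, put $t_i=4^{i-n}\delta$ and $\Sigma_i=\{g^j(z):|j|\le iN_0\}$. The sets $\Bs(t_i,\Sigma_i)$ are proper and increasing. Let $d_i$ be the largest dimension of a component of $\Bs(t_i,\Sigma_i)$ containing a generic point. Then $d_i=d_{i+1}$ for some $i$. Let $V$ be a component realizing $d_i$.

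For $|j|\le N_0$ the class $2M-g^{j*}M$ is big. As in the proof of Proposition \ref{p:gap}(1), we get $g^j(V)\subset\Bs(2t_i,\Sigma_{i+1})$. So $g^j(V)$ is a component of $\Bs(t_{i+1},\Sigma_{i+1})$, and by Lemma \ref{l:diff} the divisors defining this set have multiplicity at least $2t_i$ along it. By Lemma \ref{l:bezout}, the number of distinct $g^j(V)$ is bounded independently of $m$ and $N_0$. For large $N_0$, the proper subvariety $V$ is therefore periodic. It contains a generic point, a contradiction. The claim follows.

Let $\Gamma_i\subset Z$ be the graph of $f^i$. Its conormal bundle is $\Omega_F$, and $M|_{\Gamma_i}\le3P$ for large $m$. By Lemma \ref{l:tensor}(1), there is $s\in(0,1)$, independent of $i$ and of large $m$, such that a subspace of at least half the dimension $h$ of $H^0(Z,\ell M)$ vanishes to order $\ell s$ along $\Gamma_i$. Put $\delta=s/(24d)$ and take $N$ as in the claim.

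Choose non-zero sections $v_j$ of $\ell(2M-g^{j*}M)$ defined over $k_0$. Since $F$ is autonomous, the map
$$H^0(Z,\ell M)\to H^0(Z,2\ell M)^{\oplus(2N+1)},\qquad v\mapsto(v_j\,g^{j*}v)_{|j|\le N},$$
is $k$-linear. By the claim, Lemma \ref{l:wronski} applies to its image with $t=\lfloor\ell\delta\rfloor$. As $g$ preserves each $\Gamma_i$, the section $w$ vanishes to order at least $h\ell(s/2-\delta)$ along $\Gamma_i$ for all $|i|\le N$.

Restrict $w$ to $\{x\}\times F$ with $x$ generic, take a non-zero component, and apply Lemma \ref{l:tensor}(2) with $\xi=3h\ell P$. We obtain an effective $D\sim_\Q P$ whose multiplicity at each $f^i(x)$, $|i|\le N$, is at least $(s/2-(d+1)\delta)/6\ge\delta$. Then $D_1+D_2$ contradicts the claim at any generic point $z=(x,y)$.
\end{proof}

\section{Proof of the structure theorem}\label{s:proof}

The absence of first integrals passes to iterates, to bases of invariant fibrations and to equivariant finite covers.

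\subsection{The Albanese map}

\begin{lemma}\label{l:alb}
Let $X$ be an autonomous system without first integral.
\begin{enumerate}
\item The Albanese map $X\to A$ is surjective and smooth with connected fibers. The induced map $\sigma$ on $A$ is wild, and an iterate has unipotent linear part.
\item Every equivariant generically finite cover $X'$ of $X$ satisfies $q(X')=q(X)$.
\item The Albanese fibers have $q=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If the image were not $A$, its Ueno quotient would be a positive-dimensional variety of general type. It has a finite automorphism group, so there would be a first integral. Zero entropy makes the linear part of $\sigma$ quasi-unipotent, and then $\sigma$ is wild by \cite[Theorem 7.2]{RRZ}; see also \cite{BG}. The discriminant is invariant, hence empty. The Stein factorization is then \'etale over $A$, hence trivial.

(2) We may pass to the Galois closure and assume that $f$ commutes with its Galois group. Let $\gamma$ be an element of this group, with linear part $\gamma_0$ on $A'=\Alb(X')$. On $A'/\ker(\gamma_0-1)^0$, the fixed set of $\gamma$ is finite, non-empty and invariant. By wildness this quotient is a point. So the group acts trivially on $H^1(X')$.

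(3) The period map for $H^1$ of the fibers sends the universal cover of $A$ to a bounded domain, so it is constant and the monodromy is finite. Base change by multiplication by a suitable integer gives an equivariant cover $X'$ with trivial monodromy. Then $q(X')=\dim A+q(\text{fiber})$, and we apply (2).
\end{proof}

\begin{lemma}\label{l:homog}
Let $X\to Y$ be a fibration of autonomous systems, where $X$ has no first integral. Let $\cL$ be a line bundle whose restriction to the generic fiber is invariant and defines a birational map. Then the images of the general fibers are projectively equivalent, and each has a dense orbit under its projective automorphism group.
\end{lemma}

\begin{proof}
A general point of $X$ gives a pair, consisting of a subvariety of $\PP^r$ and a point on it, defined up to $\mathrm{PGL}_{r+1}$. Its class is unchanged by $f$. On the closure of the set of these pairs, a non-constant $\mathrm{PGL}_{r+1}$-invariant rational function would give a first integral. So there is a dense orbit by Rosenlicht's theorem.
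\end{proof}

\subsection{Equivariant bundles on abelian varieties}\label{ss:bundles}

Let $\sigma$ be a wild automorphism of an abelian variety $A\ne0$, with unipotent linear part $u$. Put $B=A$ if $u=1$, and otherwise let $B$ be the identity component of $\ker(u-1)\cap\mathrm{im}(u-1)$. Then $B\ne0$, and $\sigma$ maps each coset of $B$ to another by a translation.

If $u\ne1$, then $H_1(B)$ has positive weights for an $\mathfrak{sl}_2$-triple with raising operator $\log u$. So for $p>0$ the space $H_p(B)$ lies in the image of $\log u$ on $H_p(A)$. Hence invariant cohomology classes of positive degree restrict to zero on $B$. If $u=1$, then $\sigma$ is a translation generating a Zariski dense subgroup, so invariant bundles are homogeneous. In both cases,
\begin{equation}\label{e:B}
c|_B\equiv0\quad\text{for every }\sigma\text{-invariant }c\in\Pic(A)_\Q.
\end{equation}

\begin{lemma}\label{l:flag}
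Let $\cE$ be a vector bundle on $A$ with an isomorphism between $\sigma^*\cE$ and a twist of $\cE$ by a line bundle. After pulling back by multiplication by an integer and passing to an iterate, $\cE$ has an invariant full flag of subbundles.
\end{lemma}

\begin{proof}
By wildness, invariant saturated subsheaves are subbundles. So it suffices to find an invariant subsheaf of rank one. We use induction on $\dim A$, the case of a point being linear algebra. After an isogeny and a twist, $\det\cE$ is trivial. The twisting bundle is then torsion, so after an iterate $\sigma^*\cE\cong\cE$.

The restriction of $\cE$ to a general coset $B_a$, $a\in A/B$, is an iterated extension of elements of $\Pic^0(B)$. If $u=1$, this is the structure theorem for homogeneous bundles. If $u\ne1$, the Harder--Narasimhan filtration on the generic coset extends to invariant subsheaves, which have degree zero on $B$. So the restriction is semistable with vanishing Chern classes, and we apply \cite[Theorem 2]{Si}.

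The closed set $\{(a,M):\Hom(M,\cE|_{B_a})\ne0\}\subset A/B\times\Pic^0(B)$ is therefore generically finite over $A/B$, and it is invariant. By wildness its dominant components are \'etale over $A/B$. After a further isogeny and iterate, one of them is the graph of an invariant map $a\mapsto\cM|_{B_a}$, for some line bundle $\cM$ on $A$. Then $\sigma^*\cM\otimes\cM^{-1}$ comes from $A/B$. So the direct image of $\cE\otimes\cM^{-1}$ on $A/B$ is a non-zero bundle satisfying the hypothesis. An invariant line in it gives the required subsheaf.
\end{proof}

\subsection{Families over a curve with a fixed point}

\begin{proposition}\label{p:curve}
Let $\pi:W\to C$ be a fibration of systems over a curve, whose generic fiber $F$ is of Painlev\'e type. If $C$ has a periodic point $o$, then some periodic prime divisor over $W$ is not integrable.
\end{proposition}

\begin{proof}
We use the notation of \S\ref{ss:vol}. The idea is that an integrable component of the fiber over $o$ would force a relative Wronskian to vanish more than its degree allows.

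\smallskip
\emph{Step 1: the divisor $E$.} By Proposition \ref{p:lower} and Lemma \ref{l:upper}, $S_m^d\cdot\phi\gtrsim1$. Expanding and using Lemma \ref{l:top}(3), we find $a$ with $\theta^aL^a\eta^{d-2a}\cdot\phi>0$. We have $a>0$, because the invariant b-class $\eta|_F$ is not big. So some prime divisor $E$ over $W$, lying above $o$, satisfies
$$\theta^aL^a\eta^{d-2a}\cdot E>0.$$
There are finitely many such divisors. The condition does not depend on the ample class $L$, so they are periodic. We have $S_m^d\cdot E\gtrsim1$ and $\theta|_E\not\equiv0$.

Suppose that $E$ is integrable, with tower $(E_i)$. Choose an equivariant blow-up $W_1\to W$, centered above $o$, on which $E$ is smooth and the maps $E\to E_i$ are morphisms. We pull back $L$, $Q$ and $R_m$ to $W_1$.

\smallskip
\emph{Step 2: small subvarieties of $E$.} Let $i$ be maximal such that $\theta\not\equiv0$ on the generic fiber $\Psi$ of $E\to E_i$. Since $\theta$ is in the image of $\nabla$, the system $\Psi$ is unbounded. Let $\Phi$ be a very general fiber of $E\to E_{i+1}$, so that $\theta|_\Phi\equiv0$. No class $Q-yE$ is big on $\Phi$. Otherwise, adding a sufficiently ample class from $E_{i+1}$ would give an invariant big class on $\Psi$. In particular $\dim\Phi>0$.

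Fix an integer $s\ge1$. All implied constants below are independent of $s$. Since $R_m|_\Phi\equiv(Q+L/m)|_\Phi$, we can choose $m$ so that
$$\vol\big((R_m-yE)|_\Phi\big)<s^{-d-1}\qquad\text{for }0\le y\le s.$$
Put $\cM=\ell R_m$. The conormal bundle of $\Phi$ in $W_1$ is an extension of a trivial bundle by $\cO(-E)$. So $\cM/I_\Phi^{\ell s}\cM$ is filtered by at most $(\ell s)^{d+1-\dim\Phi}$ line bundles $(\cM-jE)|_\Phi$ with $0\le j\le\ell s$. Hence
\begin{equation}\label{e:small}
h^0(\cM/I_\Phi^{\ell s}\cM)\lesssim\ell^{d+1}.
\end{equation}

\smallskip
\emph{Step 3: the Wronskian vanishes along $E$.} The divisor $S_m$ is nef and big, and $R_m-S_m$ is effective. So there is a space $V\subset H^0(W_1,\cM)$ of dimension $h\gtrsim\ell^d$ which restricts injectively to a general fiber. By Proposition \ref{p:lower}, Lemma \ref{l:wronski} applies to the relative tangent sheaf $\cF$ with $t\lesssim\ell$. Let $b$ be the order of $w$ along $E$. It equals the order of $w$ at a very general point $x\in\Phi$.

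By \eqref{e:small}, the elements of $V\otimes\cO_{C,o}$ vanishing to order $\ell s$ along $\Phi$ form a submodule of colength $\lesssim\ell^{d+1}$. Let $\varpi$ be a uniformizer at $o$. By the elementary divisor theorem, there is a basis $(s_j)$ such that the $\varpi^{a_j}s_j$ lie in this submodule and $\sum a_j\lesssim\ell^{d+1}$. Since $\ord_x\varpi$ is fixed, Lemma \ref{l:wronski} gives
\begin{equation}\label{e:b}
b\ge h\ell s-\ord_x\varpi\sum a_j-ht\ge h\ell\,(s-O(1)).
\end{equation}

\smallskip
\emph{Step 4: the degree bound.} Put $Q'=K_{W_1/C}+\lambda(\theta+\phi)$, an invariant pseudo-effective class. The kernel of $\Omega_{W_1}\to\cF^*$ contains $\pi^*K_C$. Applying (B3) to preimages, we see that every subsheaf of $\cF^*$ has $c_1\le Q'$. Hence the existence of $w$ gives $bE\le h\ell R_m+htQ'$.

Intersect with $S_m^d$. By Lemma \ref{l:top}(3), both $R_m\cdot S_m^d$ and $Q'\cdot S_m^d$ are bounded. Since $E\cdot S_m^d\gtrsim1$, we get $b\lesssim h\ell$. This contradicts \eqref{e:b} for large $s$.
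\end{proof}

\subsection{Families over an abelian variety}\label{ss:ab}

\begin{proposition}\label{p:ab}
Let $\pi:X\to A$ be a fibration of autonomous systems, with $(A,\sigma)$ as in \S\ref{ss:bundles} and with generic fiber $F$ of Painlev\'e type. Then there is an invariant fibration $X\dashrightarrow X_1$ with $\dim X_1<\dim X$, whose restriction to a general fiber of $\pi$ is generically finite onto its image.
\end{proposition}

\begin{proof}
Let $c_0$, $\Xi$ and $F'$ be as in Lemma \ref{l:first}. The divisor $\Xi$ is the unique effective member of its class, so it extends to a horizontal invariant divisor on $X$. By wildness, $\pi$ is smooth and $\Xi$ contains no fiber.

\smallskip
\emph{Step 1: $F\setminus\Xi$ has no non-zero vector field.} The space $\mathfrak g$ of these vector fields is stable under $f$. It is the Lie algebra of $\Aut^0(F')$, which is linear because $q(F)=0$. If $\mathfrak g\ne0$, there is a dense orbit $O$ by primitivity. By Lemma \ref{l:first}(2), the image of $\bigwedge^d\mathfrak g$ in $H^0(F\setminus\Xi,-K_F)$ is a line. So the isotropy algebra is the same at all points of $O$, and hence it is zero. Thus $\Pic(O)$ is finite. The divisors of $F$ not meeting $O$ are components of $\Xi$ or zeros of this anticanonical section, so they are periodic. They span $N^1(F)$, and $F$ is bounded, a contradiction.

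\smallskip
\emph{Step 2: restriction to a curve.} Let $C$ be a very general complete intersection curve in a very general coset of $B$, and put $W=\pi^{-1}(C)$. We claim that
\begin{equation}\label{e:cy}
K_{W/C}+M\equiv\Xi|_W\quad\text{for some nef }\Q\text{-divisor }M.
\end{equation}
If $c_0=0$, then $K_X-\Xi\sim_\Q\pi^*c$ with $c$ invariant in $\Pic(A)_\Q$, and \eqref{e:B} gives the claim with $M=0$.

If $c_0>0$, then $\chi(\cO_F)=1$. So $\rho(\xi)=\pi_*(\xi\cdot\mathrm{td}_d(T_{X/A}))$ is an equivariant left inverse of $\pi^*:\Pic(A)_\Q\to\Pic(X)_\Q$. Let $L$ be ample on $X$, and put $L'=L-\pi^*\rho(L)$ and $\theta=\nabla^eL'$, where $e=e(F)$. Then $\nabla\theta$ is a pullback and lies in $\ker\rho$, so it vanishes in $\Pic(X)_\Q$. Therefore $K_X+c_0\theta-\Xi\sim_\Q\pi^*c$ with $c$ invariant, and $c\cdot C=0$ by \eqref{e:B}. Since $\sigma^m(C)$ is a translate of $C$, we have $f^{m*}L\equiv f^{m*}L'+\pi^*\rho(L)$ on $W$. Letting $m\to\infty$ shows that $\theta|_W$ is nef, and we take $M=c_0\theta|_W$.

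\smallskip
\emph{Step 3: semistability.} Take $L$ very ample and let $V_j=\bigcup_\lambda\pi_*\cO_W(jL+\lambda\Xi)$. Since $\Xi$ is contracted on the general fiber, the ranks are bounded. Each term is saturated in the next, so $V_j$ is a vector bundle on $C$. Let $\phi$ be the fiber class, and let $\mu$ be the supremum of the $a$ such that $L+\lambda\Xi-a\phi\ge0$ for some $\lambda$. Taking symmetric powers of the maximal destabilizing subbundle shows that the slopes of $V_j$ are at most $j\mu$.

Conversely, let $a<\mu$ be rational. Then $jL+\lambda\Xi-ja\phi$ is big for some $\lambda$. Write it as $G+H$, with $G$ effective and $H$ ample. By \eqref{e:cy},
$$jL+(\lambda+\lambda')\Xi\equiv\lambda'K_{W/C}+G+(H+\lambda'M)+ja\phi.$$
For large divisible $\lambda'$, (B4) shows that the slopes of $V_j$ are at least $ja$. So $\mu$ is finite and $V_j$ is semistable of slope $j\mu$.

\smallskip
\emph{Step 4: the fibration.} After a finite base change and a twist we may assume that $\mu=0$. Semistable bundles of degree zero on a curve carry flat connections compatible with morphisms and tensor products \cite[\S3]{Si}. So the kernels of $\Sym^jV_1\to V_j$ are parallel. For general $a\in A$, let $\overline F_a$ be the closure of $F_a\setminus\Xi$ in the embedding given by $H^0(F_a\setminus\Xi,L)$. We have shown that the $\overline F_a$ are projectively equivalent along $C$, hence along a general coset of $B$.

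By Step 1, their projective automorphism groups are finite. So over the generic coset, the family becomes a product after a finite extension of the function field. The constant sections define a lift of the directions of $B$, regular on $F\setminus\Xi$ and with algebraic leaves. By Step 1 such a lift is unique. Therefore it descends to a foliation on $X$ which is preserved by $f$. Its leaves define $X\dashrightarrow X_1$.
\end{proof}

\subsection{Proofs of Theorems \ref{t:main} and \ref{t:int}}\label{ss:end}

Call an autonomous system without first integral \emph{standard} if its generic Albanese fiber is bounded. By Lemma \ref{l:alb}(2), this property is invariant under dominant generically finite equivariant maps. We record three consequences.

\smallskip\noindent
(i) \emph{A standard system $X$ satisfies Theorem \ref{t:main}.} By Lemma \ref{l:alb}, some very ample $\cL$ is invariant up to a pullback from $A$. With Lemma \ref{l:flag} this gives (2) and (3). By Lemma \ref{l:homog}, the general fibers are projectively equivalent and almost homogeneous. The points of $A$ with other fibers form an invariant set which is not Zariski dense, so there are none. The Fischer--Grauert theorem gives (1).

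\smallskip\noindent
(ii) \emph{After base change by an isogeny, a standard system $X$ is birational to a tower of curve fibrations over $A$, each generic fiber of which has a periodic point.} Take rational sections $s_1,\dots,s_r$ of the direct image of $\cL$, adapted to the flag, and put $u_j=s_j/s_1$ and $K_j=\C(A)(u_1,\dots,u_j)$. Then $K_r=\C(X)$, and $f^*u_j$ is an affine function of $u_j$ over $K_{j-1}$. The algebraic closures of the $K_j$ in $\C(X)$ give the tower. When $u_j$ is transcendental over $K_{j-1}$, its poles on the corresponding curve are periodic.

\smallskip\noindent
(iii) \emph{If all autonomous systems without first integral of dimension at most $n$ are standard, then all autonomous systems of dimension at most $n$ are integrable.} The field of invariant functions defines a fibration, on whose base an iterate acts trivially. Its generic fiber is autonomous without first integral, hence standard. We continue the tower with the relative Albanese map and its quotients by the images of the powers of $u-1$. On these last steps $f$ acts by translations.

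\smallskip
It remains to prove, by induction on $n=\dim X>0$, that every autonomous system $X$ without first integral is standard. Among all invariant fibrations of all equivariant finite covers of $X$, for all iterates, choose one whose base $Y$ has the largest dimension less than $n$. Replacing $X$ by that cover, we get a morphism $X\to Y$. Its generic fiber $F$ is primitive. Indeed, the minimal field of definition of an invariant fibration of $F$ is an equivariant finite extension of $\C(Y)$. The same holds after any further equivariant finite base change. By induction, $Y$ and its equivariant finite covers are standard.

\smallskip
\emph{Case 1: $q(F)>0$.} By Lemma \ref{l:homog}, applied to a multiple of $K_X$, the fiber is not of general type. By Lemma \ref{l:first}(1), it is bounded and birational to an abelian variety. The map from $Y$ to the moduli space of polarized abelian varieties is then invariant, hence constant. So the monodromy on $H^1$ of the fibers is finite, and we may assume that it is trivial. By the global invariant cycle theorem, $X\to Y\times\Alb(X)$ is generically finite onto its image. Thus the Albanese fibers of $X$ map generically finitely into those of $Y$, and $X$ is standard.

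\smallskip
\emph{Case 2: $q(F)=0$ and $F$ is bounded.} Apply Lemma \ref{l:e} to the generic fibers of $X$ and $Y$ over $\Alb(Y)$. The generic fiber of $X\to\Alb(Y)$ is bounded, so $X$ is standard.

\smallskip
\emph{Case 3: $F$ is of Painlev\'e type.} By Proposition \ref{p:point}, $\dim Y>0$.

If $Y=\Alb(Y)$, Proposition \ref{p:ab} gives a system $X_1$ of smaller dimension. It is integrable by (iii). Then $F$ is integrable by Lemma \ref{l:base}, a contradiction.

Otherwise, by (ii) we may assume that there is a fibration $Y\to Y'$ whose generic fiber $C$ is a curve with a periodic point. Let $W\to C$ be the generic fiber of $X\to Y'$. A periodic prime divisor $E$ over $W$ comes from a periodic prime divisor over $X$. The latter is an autonomous system of dimension $n-1$, so it is integrable by (iii). By Lemma \ref{l:base}, $E$ is integrable. This contradicts Proposition \ref{p:curve}.

\smallskip
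So Case 3 does not occur, and both theorems are proved. \qed

\section{Dynamical consequences}

\begin{proof}[Proof of Corollary \ref{c:giz}]
Suppose that there is no first integral. Under either hypothesis the wild abelian variety $A$ is a point. By Theorem \ref{t:main}, an iterate of $f$ fixes an ample class. So a further iterate lies in $\Aut^0(X)$ and acts trivially on cohomology.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:zdo}]
We may replace $X$ by a generically finite equivariant cover on which the tower $(X_i)$ of \S\ref{ss:end}(ii) consists of morphisms. A proper periodic subvariety dominates $A$. At the first level $X_i$ which it does not dominate, its image is a periodic divisor. Each $X_i$ has finitely many periodic divisors, as it has no first integral \cite{Ca1}. Every point outside their preimages has a dense orbit. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:nil}]
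We may replace $f$ by an iterate and $\mu$ by an ergodic component. Factors of ergodic nilsystems are nilsystems \cite{Pa}, so we may also lift $\mu$ to a finite cover.

An irreducible subvariety of positive measure and of minimal dimension is periodic. Replacing $X$ by an equivariant resolution of it, we may assume that all proper subvarieties are null sets. A first integral would be constant almost everywhere, so there is none. By Theorem \ref{t:main}, we may then regard $\mu$ as a measure on the bundle of lines $\PP(\cE)$, where $\cE$ has an invariant flag $(\cE_i)$. By ergodicity, $\mu$ is carried by some $\PP(\cE_r)\setminus\PP(\cE_{r-1})$.

Put $U_i=\PP(\cE_r/\cE_i)\setminus\PP(\cE_{r-1}/\cE_i)$, so that $U_{r-1}=A$. The map $U_{i-1}\to U_i$ is an affine line bundle, modeled on the pullback of the equivariant line bundle $\cL_i=\Hom(\cE_r/\cE_{r-1},\cE_i/\cE_{i-1})$ on $A$. A probability measure on a complex affine line has a center which is equivariant under affine maps: take the centers of all smallest closed discs of mass at least $2/3$, and then the circumcenter of this compact set. Applied to the conditional measures, this gives an invariant measurable section of $U_{i-1}\to U_i$. We use it as the origin. By induction, $(f,\mu)$ is isomorphic to an ergodic measure on the total space of $\bigoplus\cL_i$.

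Give each $\cL_i$ a hermitian metric with translation-invariant curvature. The lift of $\sigma$ preserves the curvature, so it multiplies the metric by a constant. By recurrence and ergodicity, either the $i$-th coordinate vanishes almost everywhere, or the constant is $1$ and the coordinate has constant norm. So the measure lives on a product of unit circle bundles over $A$, and the map preserves their connections.

By the Appell--Humbert description, this torus bundle is a nilmanifold of a Heisenberg-type group. A connection-preserving lift of $\sigma$ is the composition of a translation with the unipotent automorphism acting by $u$ on $H_1(A,\mathbb R)$ and trivially on the fiber directions. It is therefore a translation on a nilmanifold of a larger nilpotent group. Its orbit closures are uniquely ergodic nilsystems \cite{Le}, and the theorem follows. The last assertion holds because a non-trivial ergodic nilsystem has a non-constant eigenfunction.
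\end{proof}

\section{Explicit examples}\label{s:ex}

\subsection{Nilmanifolds other than tori}

Let $E=\C/\mathbb Z[i]$ and let $b\in E$ generate a subgroup which is dense in the usual topology. On $A=E^3$ consider
$$\sigma(x,y,z)=(x+b,\ y+x,\ z+y).$$
The hermitian form $i(x\bar y'-y\bar x')$ is invariant under the linear part. It is the class of a line bundle $\cM$ pulled back from the first two factors. The bundle $\sigma^*\cM\otimes\cM^{-1}$ lies in $\Pic^0(E^2)=(\sigma^*-1)\Pic^0(A)$. So after a twist we have $\sigma^*\cM\cong\cM$.

An isometric lift of $\sigma$ is a zero entropy automorphism of the fourfold $\PP(\cO\oplus\cM)$. It preserves the unit circle bundle of $\cM$, which is a nilmanifold with non-zero Euler class over $A$. Its horizontal torus is $A$, on which $\sigma$ is minimal, so the Haar measure is ergodic. Thus non-abelian nilmanifolds do occur in Theorem \ref{t:nil}.

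\subsection{Birational maps}

Let $q\in\C^*$ not be a root of unity. The $q$-Painlev\'e I equation defines a birational map
$$(x,y,t)\longmapsto\Big(y,\ \frac{1+ty}{xy^2},\ qt\Big)$$
with dynamical degree one. Its generic fiber over the $t$-line has a model which is a Sakai surface \cite{Sa}. On it the map is a semilinear automorphism with quadratic degree growth, whose top class is proportional to $-K$. An invariant fibration would be given by a multiple of $-K$, which forces $q$ to be a root of unity. So this fiber is of Painlev\'e type, and by Lemma \ref{l:base} the analogue of Theorem \ref{t:int} fails for birational maps.

Our proof also uses projectivity throughout, which leaves the following open here.

\begin{question}
Do Theorems \ref{t:int} and \ref{t:nil} hold for all compact K\"ahler manifolds, with K\"ahler classes in place of ample classes?
\end{question}

\begin{thebibliography}{BCHM}
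\small

\bibitem[AI]{AI} F. Ambro, A. Ito, \emph{Successive minima of line bundles}, Adv. Math. 365 (2020).

\bibitem[AC]{AC} E. Amerik, F. Campana, \emph{Fibrations m\'eromorphes sur certaines vari\'et\'es \`a fibr\'e canonique trivial}, Pure Appl. Math. Q. 4 (2008).

\bibitem[B+]{B+} T. Bauer et al., \emph{A reduction map for nef line bundles}, in: Complex geometry (G\"ottingen, 2000), Springer, 2002.

\bibitem[BG]{BG} J. Bell, D. Ghioca, \emph{A conjecture strengthening the Zariski dense orbit problem for birational maps of dynamical degree one}, arXiv:2202.06364.

\bibitem[Bi]{Bi} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[CP]{CP} F. Campana, M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).

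\bibitem[Ca1]{Ca1} S. Cantat, \emph{Invariant hypersurfaces in holomorphic dynamics}, Math. Res. Lett. 17 (2010).

\bibitem[Ca2]{Ca2} S. Cantat, \emph{Automorphisms and dynamics: a list of open problems}, Proc. ICM 2018.

\bibitem[CPR]{CPR} S. Cantat, O. Paris-Romaskevich, \emph{Automorphisms of compact K\"ahler manifolds with slow dynamics}, Trans. Amer. Math. Soc. 374 (2021).

\bibitem[CH]{CH} J. Cao, A. H\"oring, \emph{A decomposition theorem for projective manifolds with nef anticanonical bundle}, J. Algebraic Geom. 28 (2019).

\bibitem[DLOZ]{DLOZ} T.-C. Dinh, H.-Y. Lin, K. Oguiso, D.-Q. Zhang, \emph{Zero entropy automorphisms of compact K\"ahler manifolds and dynamical filtrations}, Geom. Funct. Anal. 32 (2022).

\bibitem[EKL]{EKL} L. Ein, O. K\"uchle, R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem[Gi]{Gi} M. Gizatullin, \emph{Rational $G$-surfaces}, Izv. Akad. Nauk SSSR Ser. Mat. 44 (1980).

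\bibitem[HJ1]{HJ1} F. Hu, C. Jiang, \emph{An upper bound for polynomial volume growth of automorphisms of zero entropy}, preprint, 2024.

\bibitem[HJ2]{HJ2} F. Hu, C. Jiang, \emph{Uniform Tur\'an estimates and sharp bounds for degree and mixed orbit growth}, arXiv:2609.29877.

\bibitem[HK]{HK} J.-M. Hwang, J. Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. 325 (2003).

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[Le]{Le} A. Leibman, \emph{Pointwise convergence of ergodic averages for polynomial sequences of translations on a nilmanifold}, Ergodic Theory Dynam. Systems 25 (2005).

\bibitem[Ma]{Ma} T. Mase, \emph{Studies on spaces of initial conditions for nonautonomous mappings of the plane}, arXiv:1702.05884.

\bibitem[OZ]{OZ} K. Oguiso, D.-Q. Zhang, \emph{Wild automorphisms of projective varieties, the maps which have no invariant proper subsets}, arXiv:2002.04437.

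\bibitem[O1]{O1} OpenAI, \emph{Log abundance in characteristic zero}, preprint, 24 September 2026, github.com/openai/math.

\bibitem[O2]{O2} OpenAI, \emph{Minimal models and Mori fibre spaces for generalized log canonical $\Q$-pairs}, preprint, 24 September 2026, github.com/openai/math.

\bibitem[Pa]{Pa} W. Parry, \emph{Dynamical representations in nilmanifolds}, Compositio Math. 26 (1973).

\bibitem[PT]{PT} M. P\u aun, S. Takayama, \emph{Positivity of twisted relative pluricanonical bundles and their direct images}, J. Algebraic Geom. 27 (2018).

\bibitem[Ph]{Ph} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986).

\bibitem[RRZ]{RRZ} Z. Reichstein, D. Rogalski, J. J. Zhang, \emph{Projectively simple rings}, Adv. Math. 203 (2006).

\bibitem[Sa]{Sa} H. Sakai, \emph{Rational surfaces associated with affine root systems and geometry of the Painlev\'e equations}, Comm. Math. Phys. 220 (2001).

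\bibitem[Si]{Si} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem[TX]{TX} N. Tsakanikas, L. Xie, \emph{Remarks on the existence of minimal models of log canonical generalized pairs}, arXiv:2301.09186.

\bibitem[Xu]{Xu} K. Xu, \emph{Picard ranks and Hodge numbers of Calabi--Yau varieties}, arXiv:2611.30618.

\end{thebibliography}

\end{document}
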